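# Archimedean smooth transfer for the Jacquet–Mao relative trace formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be $\mathbb R$ or $\mathbb C$. For every $n$, we compare the Kloosterman integrals of Schwartz functions on invertible symmetric $n\times n$ matrices with those of genuine Schwartz functions on the metaplectic double cover of $GL_n(F)$. The two spaces of integrals coincide after multiplication by an explicit transfer factor, and matching functions have matching singular integrals. The proof constructs on each side an operator from rank $n-1$ to rank $n$ and identifies the two operators by descent.

## Introduction

Jacquet [J1] conjectured that orthogonal periods of cusp forms on $GL_n$ detect the lifts from the metaplectic double cover. Mao [Ma] wrote the corresponding relative trace formula in general rank. To use it, one must compare two families of Kloosterman integrals at every place. We make this comparison at the archimedean places.

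**1.** Let $F=\mathbb R$ or $\mathbb C$. Write $S_n$ for the invertible symmetric matrices, $\widetilde G_n$ for the metaplectic double cover of $GL_n(F)$, and $N,N^-$ for the upper and lower unipotent groups. Put $\theta(u)=\psi(\sum u_{i,i+1})$ on $N$ and $\theta(u)=\psi(\sum u_{i+1,i})$ on $N^-$. For an invertible diagonal matrix $a$, with the lift $s(a)$ of §1.2, set
$$I(a,\varphi)=\int_N\varphi(u^tau)\,\theta(u)^2du,\qquad J(a,f)=\int_{N^-\times N}f(u_1s(a)u_2)\,\theta(u_1)\theta(u_2)\,du_1du_2 .$$
Here $\varphi\in\mathcal S(S_n)$, and $f$ lies in the space $\mathcal S(\widetilde G_n)$ of genuine Schwartz functions. With $\gamma$ the Weil constant, put
$$\tau_n(a)=\prod_{j=1}^{n}\bigl(|2a_j|^{1/2}\gamma(a_j)\bigr)^{n-j}.$$
We say that $\varphi$ and $f$ *match* if $I(a,\varphi)=\tau_n(a)J(a,f)$ for all $a$.

The case $n=2$ goes back to [J1]. The related Bessel identities are due to Baruch–Mao [BM] over $\mathbb R$ and Chai–Qi [CQ] over $\mathbb C$. At finite places, Offen [O] proved a Fourier inversion formula for the integrals $I$. Do [D1, D2, D3] proved the fundamental lemma for the unit element in positive and in large residual characteristic, and studied the singular transfer factors. We know of no archimedean transfer theorem in general rank, and the introduction of [Z] records this case as open.

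For Hermitian matrices, the analogous theorem is due to Jacquet [J2] at finite places and to Aizenbud–Gourevitch [AG2] over $\mathbb R$. Both proofs use the Fourier transform on $M_n(F)$, which does not act on genuine functions.

**2.** We prove the following.

**Theorem A.** *Let $F=\mathbb R$ or $\mathbb C$ and $n\ge1$. Every $\varphi\in\mathcal S(S_n)$ matches some $f\in\mathcal S(\widetilde G_n)$, and every $f\in\mathcal S(\widetilde G_n)$ matches some $\varphi\in\mathcal S(S_n)$.*

Matching functions also have matching singular integrals, with explicit factors (Theorem 6.2.1 and Corollary 6.2.2). The results are local and concern Schwartz functions. We make no claim about compactly supported transfer.

The method is the descent that Muller [Mu, Theorem 4.3.5] uses for zeta functions of prehomogeneous spaces. One integrates over a unipotent radical and removes the middle piece of a grading by Weil's formula. What remains is the same problem for the centralizer of an $\mathfrak{sl}_2$-triple. For symmetric matrices this is the passage to a Schur complement.

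We apply this descent to an operator $A_n$ that turns functions on $S_{n-1}$ into Kloosterman integrals on $S_n$. On the cover, parabolic induction gives an operator $B_n$. Its descent uses the Bruhat relation in the $SL_2$ of the first simple root and produces a Hilbert symbol. Weil's relation between $\gamma$ and the Hilbert symbol identifies the two recursions. We then show that $A_n$ and $B_n$ realize every transversal jet along the most singular orbits, modulo the unipotent action. This replaces the missing Fourier transform.

Several ingredients come from elsewhere:

- The reduction to the open sets where a principal minor is nonzero follows [J2, AG2].
- The recursion of §3.1 is a form of Offen's inversion formula.
- The phase in both recursions is that of Givental's integral for the Toda chain [Gi, GKLO].
- Lemma 4.1.1 is the root exchange argument of [JPSS].

**3.** The parts are arranged as follows.

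- *Section 1* fixes normalizations and makes the first reductions.
- *Section 2* reduces the problem to distributions supported on finitely many closed orbits.
- *Sections 3 and 4* construct $A_n$ and $B_n$ and prove their descent formulas.
- *Section 5* compares the two operators and proves Theorem A.
- *Section 6* treats the singular integrals.

## 1. Normalizations and first reductions

### 1.1 Weil constants

Take $\psi(x)=e^{2\pi ix}$ on $\mathbb R$ and $\psi(x)=e^{2\pi i(x+\bar x)}$ on $\mathbb C$, with the self-dual measure and the normalized absolute value. Spaces of matrices carry the product measure in their free entries.

Let $(a,b)$ be the Hilbert symbol. Put $\gamma(a)=e^{i\pi\,\mathrm{sgn}(a)/4}$ on $\mathbb R$ and $\gamma=1$ on $\mathbb C$. Then
$$\gamma(a)\gamma(b)=\gamma(1)\gamma(ab)(a,b),\qquad \gamma(-a)=\gamma(a)^{-1}=\gamma(1)^{-2}(a,-1)\gamma(a).\tag{1}$$
For $y\in S_m$ equivalent to $\mathrm{diag}(b_1,\dots,b_m)$, put
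$$\gamma(y)=\prod_i\gamma(b_i),\qquad h(y)=\prod_{i<j}(b_i,b_j),\qquad \rho(y)=|2^m\det y|^{1/2}\gamma(y).$$
The functions $\gamma$ and $h$ are locally constant, and $\tau_n(a)=\prod_j\rho(a_j)^{n-j}$.

Write $y[v]=v^tyv$. For a Schwartz function $g(v)=\int g^*(\zeta)\psi(\zeta^tv)\,d\zeta$, Weil's formula [W] reads
$$\int g(v)\,\psi(y[v])\,dv=\rho(-y)^{-1}\int g^*(\zeta)\,\psi\bigl(-\tfrac14y^{-1}[\zeta]\bigr)\,d\zeta.\tag{2}$$
Let $\alpha$ be a Schwartz function with $\alpha(0)=1$. By (2), as $R\to\infty$,
$$\int\alpha(v/R)\,\psi(y[v]+2\xi^tv)\,dv\longrightarrow\rho(-y)^{-1}\psi(-y^{-1}[\xi]),\tag{3}$$
and the left side is bounded by a constant times $|\det y|^{-1/2}$.

### 1.2 The metaplectic group

Index the rows of $SL_{n+1}$ by $0,\dots,n$. Take the double cover of $SL_{n+1}(F)$ defined by the Hilbert symbol; it is split if $F=\mathbb C$. Let $\widetilde G_n$ be the inverse image of the matrices $\mathrm{diag}(\det g^{-1},g)$.

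This cover differs from the untwisted cover of [KP] by the cocycle $(\det g,\det g')$. By (1), multiplication by $\gamma(\det g)$ identifies the genuine functions on the two covers.

Unipotent subgroups have unique continuous lifts, compatible with conjugation, and we identify them with their lifts. With $x_{ij}(a)=1+aE_{ij}$, put
$$w_{ij}(a)=x_{ij}(a)x_{ji}(-1/a)x_{ij}(a),\qquad d_i(a)=w_{i0}(a)w_{i0}(-1),\qquad s_i=w_{i,i+1}(-1).$$
The lift of a diagonal matrix is $s(a)=d_1(a_1)\cdots d_n(a_n)$. Steinberg's relations [Mi] give, for $i\ne j$,
$$\begin{gathered}d_i(a)d_i(b)=(a,b)d_i(ab),\qquad d_i(a)d_j(b)=(a,b)d_j(b)d_i(a),\\ s_1d_1(a)s_1^{-1}=d_2(a),\qquad s_1d_2(a)s_1^{-1}=(a,-1)d_1(a).\end{gathered}\tag{4}$$

We use the following notation.

- $\widetilde G_k$ and $N_k$ are placed in the upper left corner.
- $\iota:\widetilde G_{k-1}\to\widetilde G_k$ shifts the indices $1,2,\dots$ by one.
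- $w=s_1\cdots s_{n-1}$, so that $wgw^{-1}=\iota(g)$ for $g\in\widetilde G_{n-1}$.
- $r(x)=1+\sum_j x_jE_{1,j+1}$ and $\bar r(x)=r(x)^t$.
- $\Delta_k$ is the leading principal minor of size $k$, and $w_0$ is the antidiagonal permutation matrix.
- $a'=\mathrm{diag}(a_2,\dots,a_n)$.

### 1.3 Schwartz functions

The cover $\widetilde G_n$ is a Nash group [Su]. We use the following facts about a Nash manifold $M$ [AG1, AG2, CS].

**(S1)** For a semialgebraic open set $W\subset M$, the space $\mathcal S(W)$ consists of the Schwartz functions on $M$ that are flat outside $W$. The subspace $C_c^\infty(W)$ is dense in it, and $\mathcal S(W_1\cup W_2)=\mathcal S(W_1)+\mathcal S(W_2)$.

**(S2)** Let $\Sigma\subset M$ be a closed Nash submanifold, and let $\mathcal I_k$ consist of the Schwartz functions vanishing to order $k$ on $\Sigma$. Then $\mathcal I_k/\mathcal I_{k+1}$ is the space of Schwartz sections of the $k$-th symmetric power of the complexified conormal bundle. Moreover, Borel's lemma holds:
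$$\mathcal S(M)/\mathcal S(M\setminus\Sigma)=\varprojlim\mathcal S(M)/\mathcal I_k .$$
In particular, restriction to $\Sigma$ is onto.

**(S3)** We have $\mathcal S(M\times M')=\mathcal S(M)\widehat\otimes\mathcal S(M')$. Integration along the fibres of a surjective Nash submersion is onto. Multiplication by a Nash function, or by $\psi$ of a Nash function, preserves $\mathcal S(M)$.

### 1.4 First reductions

**Lemma 1.4.1.** *If Theorem A holds in ranks $k$ and $l$, it holds for $S_k\times S_l$ and $\widetilde G_k\times\widetilde G_l$. It also holds in rank $k$ for functions depending in a Schwartz manner on a parameter in a Nash manifold.*

*Proof.* Matching pairs form a closed subspace of $\mathcal S(S_k)\oplus\mathcal S(\widetilde G_k)$ that maps onto both factors. By the open mapping theorem, a null sequence on either side is matched by a null sequence on the other.

An element of a completed projective tensor product of Fréchet spaces has the form $\sum c_i\,\varphi_i\otimes\varphi_i'$, with $\sum|c_i|<\infty$ and $\varphi_i,\varphi'_i\to0$ [T, Theorem 45.1]. Transfer this sum term by term. The same argument applies to the slices used below. ∎

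Let $O_k=\{\Delta_k\ne0\}$, on either side. Let $U_k$ be the unipotent radical of the parabolic subgroup of type $(k,n-k)$. For functions in $\mathcal S(O_k)$, put
$$\varphi^{(k)}(x_1,x_2)=\int_{U_k}\varphi\bigl(u^t\mathrm{diag}(x_1,x_2)u\bigr)\theta(u)^2du,$$
$$f^{(k)}(g_1,g_2)=\int_{U_k^-\times U_k}f\bigl(u_1g_1\iota^k(g_2)u_2\bigr)\theta(u_1)\theta(u_2)\,du_1du_2 .$$
For $k=1$ we write $\varphi_b=\varphi^{(1)}(b,\cdot)$ and $f_b=f^{(1)}(d_1(b),\cdot)$.

**Lemma 1.4.2.** *Suppose Theorem A holds in ranks less than $n$. For $0<k<n$, every function in $\mathcal S(O_k)$ has a match in $\mathcal S(O_k)$.*

*Proof.* By the Schur decomposition and (S3), the two maps above are onto the Schwartz spaces of the products. They preserve Kloosterman integrals. If $a=\mathrm{diag}(a^1,a^2)$, then
$$\tau_n(a)=\rho(a^1)^{n-k}\tau_k(a^1)\tau_{n-k}(a^2).$$
The function $\rho(x_1)$ is $N_k$-invariant, and multiplication by it is an automorphism of the Schwartz space. Apply Lemma 1.4.1. ∎

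For $D\in F^\times$, the *slice* $\{\det=D\}$ is a closed Nash submanifold on either side. Functions on the slices match if the defining identity holds whenever $\det a=D$.

**Lemma 1.4.3.** *If matching functions exist in both directions on every slice, then Theorem A holds in rank $n$.*

*Proof.* Let $z$ run through $F^{\times2}$. Then $s(z\cdot1)$ is central, and
$$s(z\cdot 1)s(a)=s(za),\qquad \tau_n(za)=|z|^{n(n-1)/4}\tau_n(a).$$
Multiplication maps $F^{\times2}\times\{\det=\pm1\}$ onto the whole space as a finite Nash covering. Lift the given function by (S3), transfer it with the parameter $z$, adjust by the power of $|z|$, and sum over the fibres. ∎

## 2. A result on the singular orbits

From now on $n\ge2$ unless stated otherwise.

### 2.1 The orbits

Put $Z=\{\Delta_1=\dots=\Delta_{n-1}=0\}$ and $Y_z=zw_0N$. Thus $Y_z$ consists of the matrices with zeros above the antidiagonal and $z$ on it. A point is *relevant* if the character in the orbital integral is trivial on its stabilizer.

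**Lemma 2.1.1.** *On either side, every relevant point of $Z$ lies in or over some $Y_z$. The set $Y_z\cap S_n$ is a single $N$-orbit: if $x=zw_0u$ is symmetric, then $x=(u^{1/2})^t\,zw_0\,u^{1/2}$.*

*Proof.* Every $N^-\times N$-orbit in $GL_n(F)$ contains a monomial matrix $g$, say with $ge_j=c_je_{\pi(j)}$. If $\pi(j)>\pi(j+1)$, then $(-gE_{j,j+1}g^{-1},E_{j,j+1})$ lies in the Lie algebra of the stabilizer. Relevance then forces $\pi(j)=\pi(j+1)+1$ and $c_j=c_{j+1}$.

So for a relevant $g$ we always have $\pi(j)\le\pi(j+1)+1$. If $\pi(k)=1$, it follows that $\pi(j)=k+1-j$ for $j\le k$, and so $\Delta_k(g)\ne0$. For $g\in Z$ this gives $k=n$ and $g=zw_0$.

Now let $x\in Z$ be symmetric and outside every $Y_z$. There is a pair $(E',E)\in\mathfrak n^-\times\mathfrak n$ with $E'x+xE=0$ on which the character is nontrivial. Then $E+E'^t$ lies in the Lie algebra of the stabilizer of $x$ in $N$, and the character is nontrivial on it.

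Finally, $zw_0u$ is symmetric exactly when $u$ is fixed by $u\mapsto w_0u^tw_0$. In that case the unipotent square root of $u$ is fixed too. ∎

### 2.2 Equivariant distributions

Let $\mathcal X$ be a slice on either side. Let $\mathbf N$ be the group acting on it, $\mathfrak n$ its real Lie algebra, and $\chi$ the character by which the orbital integrals transform. Let $\mathcal N\subset\mathcal S(\mathcal X)$ be the span of the functions $(E-d\chi(E))f$ with $E\in\mathfrak n$. An *equivariant distribution* is a continuous linear form vanishing on $\mathcal N$.

The points of $\mathcal X$ in or over the sets $Y_z$ form a finite union $Y$ of closed orbits. Let $\mathcal D$ be the space of equivariant distributions supported on $Y$.

**Proposition 2.2.1.** *If $f\in\mathcal S(\mathcal X)$ is annihilated by $\mathcal D$, then*
$$f\in\mathcal N+\sum_{0<k<n}\mathcal S(O_k\cap\mathcal X).$$

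*Proof.* On the cover, we argue with all Schwartz functions and take genuine parts at the end.

1) We first show that $f\in\mathcal N+\mathcal S(\mathcal X\setminus Y)$. Put $\mathcal J_k=\mathcal S(\mathcal X)/\mathcal I_k$, where vanishing is taken along $Y$. Stabilizers act unipotently on conormal spaces. Hence $\mathcal J_k$ has a finite filtration with quotients $\mathcal S(\mathbf N/\mathbf N_y)$.

Shapiro's lemma for Schwartz functions [CS] gives
$$H_i\bigl(\mathfrak n,\mathcal S(\mathbf N/\mathbf N_y)\otimes\chi^{-1}\bigr)\simeq H_i(\mathfrak n_y,\chi^{-1}).$$
Thus $H_0$ and $H_1$ of $\mathcal J_k\otimes\chi^{-1}$ are finite-dimensional.

The twisted differential $\partial_k:\mathfrak n\otimes\mathcal J_k\to\mathcal J_k$ has image of finite codimension, so its image is closed. By the hypothesis and Hahn–Banach, the affine space $P_k=\partial_k^{-1}(f)$ is nonempty.

For $l\ge k$, the image of $P_l$ in $P_k$ is stable under translation by all $1$-boundaries. These have finite codimension in $\ker\partial_k$, so the images stabilize as $l$ grows. Therefore $\varprojlim P_k\neq\emptyset$, and (S2) gives the assertion.

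2) It remains to remove $Z\setminus Y$. Iterated singular loci and orbit dimension give a finite stratification of this set by invariant Nash submanifolds. We treat the strata in order, so that the current stratum $\Sigma$ is closed in the current open set $W$.

The stabilizer algebras form a Nash bundle on $\Sigma$. By Lemma 2.1.1, $d\chi$ is nonzero on each fibre. Choose a Nash section $x\mapsto\sum c_j(x)E_j$ on which $d\chi$ equals $i$, with $E_j$ a basis of $\mathfrak n$ and $c_j$ real. Extend the $c_j$ to a Nash tubular neighbourhood $W'$ of $\Sigma$. On $\mathcal S(W')$, put
$$Lg=\sum_j(E_j-d\chi(E_j))(c_jg)\in\mathcal N .$$

The vector field $\sum c_jE_j$ vanishes on $\Sigma$, so $L$ preserves the filtration $\mathcal I_k$. Since $\Sigma$ is invariant, the linearization of this field on the normal bundle is the isotropy action, which is nilpotent. Thus $L$ acts on $\mathcal I_k/\mathcal I_{k+1}$ by a Nash bundle endomorphism of the form
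$$(\text{nilpotent})+(\text{real scalar})-i .$$
This endomorphism is invertible, with Nash inverse. By (S2), $\mathcal S(W')\subset\mathcal N+\mathcal S(W'\setminus\Sigma)$. By (S1), $\mathcal S(W)\subset\mathcal N+\mathcal S(W\setminus\Sigma)$.

After the last stratum we reach $\mathcal X\setminus Z=\bigcup_k(O_k\cap\mathcal X)$, and (S1) finishes the proof. ∎

**Lemma 2.2.2.** *Let $T\mapsto T'$ be an injective linear map from $\mathcal D$ to the tempered distributions on a Nash manifold $M$. Suppose that all the $T'$ transform by a fixed character under a unipotent Nash group, and are supported on a fixed finite union of closed orbits. Then for every $f\in\mathcal S(\mathcal X)$ there is $e\in\mathcal S(M)$ with $T'(e)=T(f)$ for all $T\in\mathcal D$.*

*Proof.* The top transversal symbol of an equivariant distribution on an orbit is determined by its value at one point. So the $T'$ of bounded transversal order form a finite-dimensional space. In particular, $\mathcal D$ has countable dimension, and the $T'$ dominated by any given continuous seminorm form a finite-dimensional space.

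Eidelheit's theorem [MV, Theorem 26.27] says that linearly independent continuous forms on a Fréchet space, whose span has this last property, take arbitrary prescribed values. Apply it to the image of a basis of $\mathcal D$. ∎

## 3. Descent for symmetric matrices

### 3.1 The operator $A_n$

Let $\mathrm{Sym}_m$ be the space of all symmetric matrices. For $\varphi\in\mathcal S(S_m)$ and $\alpha\in F^\times$, put
$$\widehat\varphi(X)=\int\varphi(y)\psi(\mathrm{tr}\,yX)\,dy,\qquad Q_m\varphi(a)=\int_{N_m}\widehat\varphi(ua^{-1}u^t)\,\theta(u)^{-2}du,$$
$$K_\alpha\varphi(y)=\rho(-y/\alpha)^{-1}\psi\bigl(-\alpha(y^{-1})_{mm}\bigr)\varphi(y).$$
The operator $K_\alpha$ preserves $\mathcal S(S_m)$. For $\varphi\in\mathcal S(S_{n-1})$, define
$$A_n\varphi(a)=Q_{n-1}(K_{a_n}\varphi)(a_1,\dots,a_{n-1}).$$
In rank zero, functions are constants, and $A_1$ is the identity.

Fix $\chi_0\in C_c^\infty(F)$ equal to $1$ near $0$. Put $\beta_\varepsilon(x)=1-\chi_0(x/\varepsilon)$ for $\varepsilon>0$.

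**Proposition 3.1.1.**

*1) If $\varphi\in\mathcal S(S_{n-1}\cap\{y_{11}\ne0\})$, then*
$$A_n\varphi(a)=\int_{F^\times}|b|^{n-2}\,\psi\Bigl(\frac b{a_1}-\frac{a_2}b\Bigr)\prod_{j=2}^n\rho(-b/a_j)^{-1}\,A_{n-1}\varphi_b(a')\,db.\tag{5}$$

*2) For every $\varphi\in\mathcal S(S_{n-1})$, we have $A_n(\beta_\varepsilon(y_{11})\varphi)(a)\to A_n\varphi(a)$ as $\varepsilon\to0$. The same holds for $Q_{n-1}$.*

*Proof.* 1) For $n=2$ this is the definition. Let $m=n-1\ge2$, and write
$$y=r(x)^t\mathrm{diag}(b,y')r(x),\qquad u=\begin{pmatrix}1&\zeta\\0&u'\end{pmatrix}.$$
Then $dy=|b|^{m-1}db\,dx\,dy'$, and
$$\mathrm{tr}(yua^{-1}u^t)=\frac b{a_1}+\sum_{j=2}^m\frac b{a_j}\bigl(\zeta_{j-1}+(xu')_{j-1}\bigr)^2+\mathrm{tr}(y'u'a'^{-1}u'^t).$$
Integrate over $\zeta$ against $\psi(-2\zeta_1)$, using (3) and dominated convergence. Since $(xu')_1=x_1$, the integral is
$$\psi(2x_1-a_2/b)\prod_{j=2}^m\rho(-b/a_j)^{-1}.$$
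The function $(b,y')\mapsto\varphi_b(y')$ is Schwartz, so we may next integrate over $u'$. This gives
$$Q_m\varphi(a)=\int|b|^{m-1}\psi\Bigl(\frac b{a_1}-\frac{a_2}b\Bigr)\prod_{j=2}^m\rho(-b/a_j)^{-1}\,Q_{m-1}\varphi_b(a')\,db.\tag{6}$$
Finally, $(K_\alpha\varphi)_b=\rho(-b/\alpha)^{-1}K_\alpha\varphi_b$. Together with (6), this proves (5).

2) The cutoff commutes with $K_{a_n}$, so it suffices to treat $Q_{n-1}$. The Fourier transform of $\chi_0(y_{11}/\varepsilon)\varphi$ is the convolution of $\widehat\varphi$, in the variable $X_{11}$, with a function bounded by $C|\varepsilon|$. It is therefore bounded by $|\varepsilon|$ times a fixed rapidly decreasing function of the other entries. On the orbit $X=ua^{-1}u^t$, these entries determine $u$ polynomially. Hence the orbital integral is $O(|\varepsilon|)$. ∎

### 3.2 Realization by Kloosterman integrals

Let $p\in\mathcal S(S_{n-1}\times F^{n-1}\times F)$. Define a Schwartz function on $\mathrm{Sym}_n$, and one on the slice $\det x=D$, by
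$$\Psi_p\begin{pmatrix}X'&v\\v^t&c\end{pmatrix}=\int p(y,v,c)\,\psi(\mathrm{tr}\,yX')\,dy,\qquad\varphi_p(x)=\Psi_p(x^{-1}).$$
Put $g_{y,c}(v)=p(y,\,y^{-1}e_{n-1}+v,\,c)$ and
$$\mathcal Rp(y,c)=\int g^*_{y,c}(\zeta)\,\psi\bigl(-\tfrac c4\,y^{-1}[\zeta]\bigr)\,d\zeta .$$
The map $\mathcal R$ is composed of a Nash change of variables, a partial Fourier transform, an invertible multiplier and an integration. So it maps onto $\mathcal S(S_{n-1}\times F)$.

**Proposition 3.2.1.** *For $\det a=D$, we have $I(a,\varphi_p)=A_n\bigl(\mathcal Rp(\cdot,1/a_n)\bigr)(a)$.*

*Proof.* We have $I(a,\varphi_p)=\int_N\Psi_p(ua^{-1}u^t)\theta(u)^{-2}du$. Put $c=1/a_n$, and let $\xi\in F^{n-1}$ be the last column of $u$ above the diagonal. The integral over $\xi$ is the Fourier transform in $y$ of
$$\int p(y,c\xi,c)\,\psi\bigl(c\,y[\xi]-2\xi_{n-1}\bigr)\,d\xi .$$
Substitute $c\xi=y^{-1}e_{n-1}+v$. The phase becomes $\bigl(y[v]-(y^{-1})_{n-1,n-1}\bigr)/c$. By (2), the integral equals $K_{a_n}(\mathcal Rp(\cdot,c))(y)$. The remaining integration, over $N_{n-1}$, is $Q_{n-1}$. ∎

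**Proposition 3.2.2.** *For every $\varphi$ on the slice, there is $p$ such that $T(\varphi_p)=T(\varphi)$ for all $T\in\mathcal D$.*

*Proof.* Let $T\in\mathcal D$ be supported on one orbit $Y_z\cap S_n$. Through $X=x^{-1}$, regard $T$ as a tempered distribution on $\mathrm{Sym}_n$. It satisfies $T(uXu^t)=\theta(u)^{-2}T(X)$ and is supported on the affine space
$$Y_z^*=\{X:\ X_{ij}=1/z\text{ if }i+j=n+1,\quad X_{ij}=0\text{ if }i+j>n+1\}.$$
Let $X^\parallel$ denote the entries with $i+j\le n$, and $X^\perp$ the others.

By Lemma 2.1.1, the point of $Y_z^*$ with coordinates $X^\parallel$ is $\sigma(z^{-1}w_0)\sigma^t$. Here $\sigma\in N$ depends polynomially on $X^\parallel$, and
$$\theta(\sigma)^{-2}=\psi\Bigl(-z\sum_{i+j=n}X_{ij}\Bigr).$$
The polynomial map $(X^\parallel,X^\perp)\mapsto\sigma X^\perp\sigma^t$ is the identity on $Y_z^*$ and a diffeomorphism near it. By equivariance, the pullback of $T$ is the product of $\theta(\sigma)^{-2}$ and a distribution in $X^\perp$ supported at a point.

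Change variables back and integrate by parts. This writes $T$ as a finite sum of terms
$$P(X^\parallel)\,\psi\Bigl(-z\sum_{i+j=n}X_{ij}\Bigr)\otimes\partial^\alpha\delta(X^\perp-z^{-1}w_0),$$
where $P$ is a polynomial in the real coordinates.

All the entries $X^\parallel$ belong to the block $X'$. Hence the partial Fourier transform $p\mapsto T(\Psi_p)$ is supported on
$$y_{ij}=0\ \ (i+j<n),\qquad y_{ij}=z\ \ (i+j=n),\qquad v=e_1/z,\qquad c=0 .$$
This is a closed orbit of $N_{n-1}$, and $y$ is invertible on it. So if $T\ne0$, its transform remains nonzero on $\mathcal S(S_{n-1}\times F^{n-1}\times F)$. The transform is $N_{n-1}$-equivariant, and different values of $z$ give disjoint supports. Apply Lemma 2.2.2. ∎

## 4. Descent for the metaplectic group

In this section $\mathcal X$ is the slice $\det=D$ of $\widetilde G_n$, and $(g\cdot f)(x)=f(g^{-1}x)$.

Let $V\subset N$ be the group of the last column. Let $\mathcal O\subset\mathcal X$ be the open set where the lower left block of size $n-1$ is invertible. It contains $Y$. Its elements are uniquely
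$$g=r(\lambda)\,d_1(t)\,\iota(m)\,w\,v,\qquad\lambda\in F^{n-1},\quad m\in\widetilde G_{n-1},\quad v\in V,\quad t=D/\det m .$$
Here $m$ lies over the lower left block, so $g_{21}=m_{11}$.

Write $\lambda=(\lambda',\lambda_{n-1})$ and put
$$c=\Delta_{n-1}(g)/D=(-1)^n\lambda_{n-1}/t .$$
Then $(\lambda',c,m,v)$ are Nash coordinates on $\mathcal O$. For $\nu\in F^{n-2}$, the element $r_\nu=r(\nu,0)$ acts by translating $\lambda'$.

### 4.1 Averaging

**Lemma 4.1.1.** *Let $T$ be a continuous linear map from $\mathcal S(\mathcal X)$ to a Fréchet space. Suppose $T(u\cdot f)=\theta(u)T(f)$ for all $u\in N^-$ with $u_{21}=0$.*

*1) The function $\nu\mapsto T(r_\nu\cdot f)$ decreases rapidly. This holds uniformly for $f$ in a bounded set and $T$ in an equicontinuous set.*

*2) If $T^\natural(f)=\int T(r_\nu\cdot f)\,d\nu$ vanishes for all $f$, then $T=0$.*

*Proof.* 1) For $1\le k\le n-2$, put
$$E_k=E_{k+2,1}-\sum_{j\le k}\nu_jE_{k+2,j+1}.$$
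For $\eta\in F$ we have $\theta(1+\eta E_k)=\psi(-\eta\nu_k)$. With the convention $\nu_{n-1}=0$,
$$r_\nu^{-1}E_kr_\nu=(e_{k+2}-\nu_{k+1}e_1)\Bigl(e_1^t+\sum_{j>k}\nu_je_{j+1}^t\Bigr).$$
The right side has trace zero and involves only the $\nu_j$ with $j>k$.

Differentiate the equivariance relation and use descending induction on $k$. For every polynomial $P$ in the real coordinates of $\nu$, we obtain an element $L_P$ of the enveloping algebra such that
$$P(\nu)\,T(r_\nu\cdot f)=T(r_\nu\cdot L_Pf).$$
In each seminorm, the right side has polynomial growth of a degree independent of $P$. This proves 1).

2) Let $T_k$ be the average over $\nu_1,\dots,\nu_k$, with the other coordinates zero. Thus $T_0=T$ and $T_{n-2}=T^\natural$. For such $\nu$ we have $r_\nu x_{k+2,1}(\eta)r_\nu^{-1}=1+\eta E_k$. Hence
$$T_k\bigl(x_{k+2,1}(\eta)\cdot f\bigr)=\int\psi(-\eta\nu_k)\,T_{k-1}\bigl(x_{1,k+1}(\nu_k)\cdot f\bigr)\,d\nu_k .$$
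By Fourier inversion, $T_k=0$ implies $T_{k-1}=0$. ∎

Apply part 1) to the projection onto $\mathcal S(\mathcal X)/\overline{\mathcal N}$. For each $q\in\mathcal S(\mathcal O)$, the average of $r_\nu\cdot q$ converges in this Fréchet space. Choose a representative $f_q\in\mathcal S(\mathcal X)$. Then $T(f_q)=T^\natural(q)$ for every equivariant distribution $T$.

**Proposition 4.1.2.** *For every $f\in\mathcal S(\mathcal X)$, there is $q\in\mathcal S(\mathcal O)$ such that $T(f_q)=T(f)$ for all $T\in\mathcal D$.*

*Proof.* For $T\in\mathcal D$, the distribution $T^\natural$ is invariant under the $r_\nu$ and equivariant under $N$ on the right. It is supported on $\bigcup_\nu r_\nu Y$. This is a finite union of closed orbits of the product of these two unipotent groups, and it lies in $\mathcal O$. By Lemma 4.1.1, the map $T\mapsto T^\natural|_{\mathcal S(\mathcal O)}$ is injective. Apply Lemma 2.2.2. ∎

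### 4.2 The operator $B_n$

Fix $a$ with $\det a=D$. For a genuine Schwartz function $H(\lambda',m)$, put
$$\langle H\rangle_a=\int_{N^-\times N_{n-1}}H(\lambda',m)\,\theta(v)^{-1}\theta(u_1)\theta(u_2)\,du_1du_2 .$$
Here $(\lambda',c,m,v)$ are the coordinates of $u_1s(a)u_2$, and the integrand is zero outside $\mathcal O$. On this orbit $c=1/a_n$. For $q\in\mathcal S(\mathcal O)$, integration over $V$ gives
$$J(a,q)=\Bigl\langle\int q(\cdot,1/a_n,\cdot,v)\,\theta(v)\,dv\Bigr\rangle_a.\tag{7}$$
Every Schwartz $H$ arises in this way, and the integral defining $\langle H\rangle_a$ converges absolutely.

Let $\mathcal B$ be the space of genuine smooth functions $H(\lambda',m)$ all of whose $\lambda'$-derivatives are Schwartz in $m$, uniformly in $\lambda'$. Fix $\alpha\in C_c^\infty(F^{n-2})$ of integral $1$. Extend the bracket to $\mathcal B$ by
$$\langle H\rangle_a=\int\bigl\langle\alpha(\lambda'-\nu)H\bigr\rangle_a\,d\nu.\tag{8}$$
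By (7) and Lemma 4.1.1, the integrand decreases rapidly, uniformly on bounded subsets of $\mathcal B$. The extension therefore has the following property:

$(*)$ If a bounded family in $\mathcal B$ converges to $H$, locally uniformly in $\lambda'$ with values in $\mathcal S(\widetilde G_{n-1})$ and with all derivatives, then its brackets converge to $\langle H\rangle_a$.

Regard $f\in\mathcal S(\widetilde G_{n-1})$ as an element of $\mathcal B$ independent of $\lambda'$, and define
$$B_nf(a)=\langle f\rangle_a .$$
This is a continuous linear form in $f$. For $n=1$ we have $B_1f=f(1)$.

The map
$$\mathcal Rq(m,c)=\iint q(\lambda',c,m,v)\,\theta(v)\,d\lambda'dv$$
sends $\mathcal S(\mathcal O)$ onto $\mathcal S(\widetilde G_{n-1}\times F)$. Applying (7) and $(*)$ to averages of $r_\nu\cdot q$ over large balls gives
$$J(a,f_q)=B_n\bigl(\mathcal Rq(\cdot,1/a_n)\bigr)(a).\tag{9}$$

**Proposition 4.2.1.**

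*1) If $f\in\mathcal S(\widetilde G_{n-1}\cap\{m_{11}\ne0\})$, then*
$$B_nf(a)=|a_1|^{1-n}\int_{F^\times}|b|^{n-2}\,\psi\Bigl(\frac b{a_1}-\frac{a_2}b\Bigr)\,B_{n-1}\bigl((-a_1,t)f_b\bigr)(a')\,db,\tag{10}$$
*where $t$ denotes the function $m'\mapsto D/(b\det m')$ on $\widetilde G_{n-2}$.*

*2) For every $f\in\mathcal S(\widetilde G_{n-1})$, we have $B_n(\beta_\varepsilon(m_{11})f)(a)\to B_nf(a)$ as $\varepsilon\to0$.*

*Proof.* 1) Both sides are continuous in $f$, so we may assume that $f$ has compact support. Take $\chi_1\in C_c^\infty(F^{n-2})$ equal to $1$ near $0$. By $(*)$, $B_nf(a)$ is the limit of the absolutely convergent integrals $\langle\chi_1(\lambda'/R)f\rangle_a$.

*Coordinates.* Outside a null set, write
$$u_1=\iota(\bar r(\xi))\,x_{21}(\eta)\,\iota(u_1'),\qquad u_2=\iota(u_2')\,r(\zeta),$$
with $\xi,\zeta\in F^{n-2}$, $\eta\in F^\times$, $u_1'\in N^-_{n-1}$ and $u_2'\in N_{n-2}$. The measure is $|\eta|^{n-2}d\eta\,d\xi\,d\zeta\,du_1'du_2'$. The character is $\psi(\eta+\xi_1+\zeta_1)\theta(u_1')\theta(u_2')$, where $\xi_1$ and $\zeta_1$ are absent if $n=2$.

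With $g'=u_1's(a')u_2'$, the point of the orbit is
$$g=\iota(\bar r(\xi))\,x_{21}(\eta)\,d_1(a_1)\,\iota(g')\,r(\zeta).$$
It lies in $\mathcal O$ exactly when $g'$ lies in the corresponding open set of rank $n-1$. In that case write
$$g'=r(\mu)\,d_1(t')\,\iota(m')\,w'v',$$
and put
$$b=\eta a_1,\qquad t=t'/\eta,\qquad\Lambda=d_1(a_1)\,d_2(t')\,\iota^2(m')\,\iota(w').$$

*The unipotent factors.* We use the two identities
$$x_{21}(\eta)=x_{12}(1/\eta)\,w_{12}(-1/\eta)\,x_{12}(1/\eta),\qquad x_{12}(1/\eta)\,\iota(r(\mu))=\iota(r(\mu))\,r\bigl(\eta^{-1}(1,\mu)\bigr).$$
Move $\iota(r(\mu))$ to the left of $w_{12}(-1/\eta)$, and move $r(\eta^{-1}(1,\mu))$ to the right of $\Lambda$. This gives
$$x_{21}(\eta)d_1(a_1)\iota(g')=r\bigl(\eta^{-1}(1,-\mu)\bigr)\;w_{12}(-1/\eta)\Lambda\;r\bigl(b^{-1}(\mu m',(-1)^nt')\bigr)\,\iota(v').$$
These steps use only the Bruhat relation, conjugation of unipotent elements, and identities within unipotent groups. They are therefore valid in the cover.

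*The sign.* We have $w_{12}(-1/\eta)=d_1(\eta)^{-1}s_1d_1(\eta)$, and $s_1$ commutes with $\iota^2(m')$. By (4),
$$\begin{aligned}w_{12}(-1/\eta)\Lambda&=(t',-1)\,d_1(\eta)^{-1}d_2(\eta)d_2(a_1)d_1(t')\,\iota^2(m')\,w\\&=(t',-1)(\eta,a_1)(b,t')(\eta,t)\;d_1(t)\,d_2(b)\,\iota^2(m')\,w\\&=(-a_1,t)\;d_1(t)\,\iota\bigl(d_1(b)\iota(m')\bigr)\,w .\end{aligned}$$
Consequently
$$g=(-a_1,t)\;r(\lambda)\,d_1(t)\,\iota\bigl(\bar r(\xi)\,d_1(b)\,\iota(m')\,r(x)\bigr)\,w\,v,$$
where $v\in V$ and
$$\lambda=\eta^{-1}(1+\mu\cdot\xi,\,-\mu),\qquad x=\zeta+\mu m'/b .$$

*The phase.* If $n\ge3$, then $\theta(v)=\theta(v')$ and $(\mu m')_1=g'_{11}=a_2$. So $\psi(\zeta_1)=\psi(x_1-a_2/b)$. If $n=2$, then $\theta(v)^{-1}=\psi(-a_2/b)$. In both cases the new phase is $\psi(b/a_1-a_2/b)$.

*The limit.* Change variables from $(\eta,\zeta)$ to $(b,x)$. The variables $(b,\xi,x,m')$ stay in a compact set. For fixed $(b,\xi,x)$, the integral over $(u_1',u_2')$ is the rank $n-1$ bracket at $a'$ of
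$$(-a_1,t)\,f\bigl(\bar r(\xi)d_1(b)\iota(m')r(x)\bigr)\,\chi_1(\lambda'/R).$$
On the orbit, the last coordinate of $\mu$ is a smooth function of $m'$, and $\lambda'$ is affine in the remaining coordinates of $\mu$. So these functions are bounded in the space $\mathcal B$ of rank $n-1$, uniformly in $R\ge1$ and $(b,\xi,x)$.

Let $R\to\infty$ and apply $(*)$. Integration over $\xi$ and $x$ against $\psi(\xi_1+x_1)$ produces $f_b$, and (10) follows.

2) The forms $q\mapsto J(a,\beta_\varepsilon(g_{21})q)$ are equicontinuous. They satisfy the hypothesis of Lemma 4.1.1, because the elements of $N^-$ occurring there do not change the second row. The elements $r_\nu$ do not change it either. Hence the integrand of (8) for $\beta_\varepsilon(m_{11})f$ decreases rapidly, uniformly in $\varepsilon$.

For each $\nu$ this integrand converges as $\varepsilon\to0$, since $g_{21}=a_1(u_1)_{21}$ is nonzero almost everywhere on the orbit. Dominated convergence gives the result. ∎

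## 5. Application to transfer

### 5.1 Comparison of the two operators

Put $C_0=|2|^{1/2}\gamma(1)^{-3}$. For $x\in S_n$ and $y\in S_{n-1}$, define
$$\omega_n(x)=C_0^{\,n(n-1)/2}\,h(x)\bigl(\gamma(x)|\det x|^{-1/2}\bigr)^{n-1},$$
$$\kappa_n(y,x)=\rho(y)\,\bigl(\det y,\,(-1)^n\det x\bigr)\,\omega_n(x).$$
The function $\omega_n$ is $N$-invariant, nonzero and locally constant on each slice.

**Proposition 5.1.1.** *Let $n\ge1$. If $\varphi\in\mathcal S(S_{n-1})$ and $f\in\mathcal S(\widetilde G_{n-1})$ match, then for all $a$,*
$$A_n\bigl(\kappa_n(\cdot,a)\varphi\bigr)(a)=\tau_n(a)\,B_nf(a).$$

*Proof.* We argue by induction on $n$. The case $n=1$ is immediate, since $\kappa_1=1$.

Multiplying both functions by $\beta_\varepsilon(\Delta_1)$ preserves matching. By part 2) of Propositions 3.1.1 and 4.2.1, we may therefore assume that both are Schwartz functions on $\{\Delta_1\ne0\}$.

Then $\rho(b)^{2-n}\varphi_b$ matches $f_b$ for every $b$. This remains true after multiplying both by $(-a_1,t)$, which depends only on the determinant. By (5), (10) and the induction hypothesis, it suffices to prove
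$$\frac{\kappa_n(\mathrm{diag}(b,y'),a)}{\kappa_{n-1}(y',a')}=(-a_1,t)\,\rho(a_1)^{n-1}|a_1|^{1-n}\rho(b)^{2-n}\prod_{j=2}^n\rho(-b/a_j).\tag{11}$$

Put $\delta'=\det y'$ and $D'=\det a'$. Then $D=a_1D'$ and $t=D/(b\delta')$, so $(-a_1,t)=(-a_1,D'b\delta')$. By (1),
$$\gamma(b)^{-1}\gamma(ba_j)^{-1}=\gamma(1)^{-3}\gamma(a_j)\,(b,-a_j)(-1,a_j).$$
The right side of (11) therefore equals
$$\rho(b)\cdot\bigl(b,(-1)^nD\bigr)(\delta',-a_1)\cdot C_0^{\,n-1}(a_1,D')\,\gamma(a_1)^{n-1}\gamma(a')\,|a_1|^{-\frac{n-1}2}|D'|^{-\frac12}.$$
The three factors separated by dots are the ratios of the three factors of $\kappa_n$ and $\kappa_{n-1}$. This proves (11). ∎

### 5.2 Proof of Theorem A

For $n=1$, the matching condition is $\varphi(a)=f(d_1(a))$, and the theorem is clear. Let $n\ge2$ and assume the theorem in lower ranks. By Lemma 1.4.3, we may work on a slice $\det=D$.

Call $p$ and $q$ *associated* if there is $e\in\mathcal S(S_{n-1}\times F)$ such that $e(\cdot,c)$ matches $\mathcal Rq(\cdot,c)$ for every $c$, and
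$$\mathcal Rp(y,c)=\rho(y)\,\bigl(\det y,(-1)^nD\bigr)\,e(y,c).$$
Both maps $\mathcal R$ are onto. So by induction and Lemma 1.4.1, every $p$ has an associated $q$, and every $q$ has an associated $p$.

For an associated pair, Proposition 3.2.1, Proposition 5.1.1 and (9) give
$$I(a,\omega_n\varphi_p)=\tau_n(a)\,J(a,f_q)\qquad(\det a=D).\tag{12}$$

Let $f$ be given on the slice. Choose $q$ by Proposition 4.1.2. By Proposition 2.2.1,
$$f-f_q\in\mathcal N+\sum_{0<k<n}\mathcal S(O_k\cap\mathcal X).\tag{13}$$
The elements of $\mathcal N$ have zero orbital integrals. The other summands extend to $O_k$ by (S2), so they have matches by Lemma 1.4.2. The function $f_q$ has a match by (12). Hence $f$ has a match.

Conversely, let $\varphi$ be given on the slice. Apply Proposition 3.2.2 to $\varphi/\omega_n$ to obtain $p$. Multiplication by $\omega_n$ preserves $\mathcal D$, so $\varphi-\omega_n\varphi_p$ is annihilated by $\mathcal D$. Proposition 2.2.1, Lemma 1.4.2 and (12) now give a match for $\varphi$. ∎

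## 6. The singular integrals

### 6.1 The most singular orbits

Define lifts of $zw_0$ by $\widetilde z_1=d_1(z)$ and $\widetilde z_n=d_1((-1)^{n-1}z)\,\iota(\widetilde z_{n-1})\,w$. Put
$$\Omega_n(z,\varphi)=\int_{Y_z\cap S_n}\varphi(x)\,\psi\Bigl(z^{-1}\!\!\sum_{i+j=n+2}\!\!x_{ij}\Bigr)dx,\qquad\widetilde\Omega_n(z,f)=\int_Nf(\widetilde z_nu)\,\theta(u)\,du .$$
The dimension of $Y_z\cap S_n$ is $d=\lfloor n^2/4\rfloor$. Put $j_n(z)=|z|^{2d}\,|2|^{\lfloor n/2\rfloor-d}$.

Take $D=\det(zw_0)$. Inversion gives $dx=|z|^{2d}dX$ on $Y_z^*$. Fourier inversion in the entries $X^\parallel$, of which $d-\lfloor n/2\rfloor$ are off the diagonal, then gives
$$\Omega_n(z,\varphi_p)=|z|^{2d}\int_{Y_z^*}\Psi_p(X)\,\psi\Bigl(-z\!\sum_{i+j=n}\!X_{ij}\Bigr)dX=j_n(z)\,\Omega_{n-1}\bigl(z,\mathcal Rp(\cdot,0)\bigr).\tag{14}$$
Here we used $\mathcal Rp(y,0)=p(y,y^{-1}e_{n-1},0)$, and $y^{-1}e_{n-1}=e_1/z$ on the orbit.

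On the cover, $\widetilde z_nu'v=d_1((-1)^{n-1}z)\,\iota(\widetilde z_{n-1}u')\,wv$ for $u'\in N_{n-1}$ and $v\in V$. Hence
$$\widetilde\Omega_n(z,f_q)=\widetilde\Omega_{n-1}\bigl(z,\mathcal Rq(\cdot,0)\bigr).\tag{15}$$

**Lemma 6.1.1.** *If $I(a,\varphi)=0$ for all $a$, then $\Omega_n(z,\varphi)=0$ for all $z$. The same holds on a slice.*

*Proof.* A function on a slice can be extended using the central action and a cutoff near $1$. So it suffices to treat $\varphi\in\mathcal S(S_n)$. We use induction on $n$, the case $n=1$ being clear.

Formula (6), Proposition 3.1.1(2) and induction on the size show that $Q_n\varphi=0$. By (14) in size $n+1$, the number $\Omega_n(z,\varphi)$ is a multiple of
$$\int\widehat\varphi(X)\,\psi\Bigl(-z\!\sum_{i+j=n+1}\!X_{ij}\Bigr)dX .$$
The integral runs over the matrices whose lower right block $X''$ lies in the set $Y_z^*$ of size $n-1$.

Write $X=r(\zeta)\,\mathrm{diag}(c,X'')\,r(\zeta)^t$, and put
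$$\Phi_c(X'')=\int\widehat\varphi(X)\,\psi(-2\zeta_1)\,d\zeta .$$
The integral above is then a multiple of $\int\Omega_{n-1}\bigl(z,\,x\mapsto\Phi_c(x^{-1})\bigr)\,dc$.

After a cutoff in the determinant, $x\mapsto\Phi_c(x^{-1})$ is a Schwartz function. For $c\ne0$, its regular Kloosterman integrals are multiples of $Q_n\varphi(1/c,a')$, which is zero. The induction hypothesis finishes the proof. ∎

### 6.2 Matching

Define $c_1=1$ and $c_n(z)=j_n(z)\,\kappa_n(zw_0,zw_0)\,c_{n-1}(z)$. The two arguments of $\kappa_n$ have sizes $n-1$ and $n$.

**Theorem 6.2.1.** *If $\varphi$ and $f$ match, then $\Omega_n(z,\varphi)=c_n(z)\,\widetilde\Omega_n(z,f)$ for all $z\in F^\times$.*

*Proof.* We use induction on $n$, the case $n=1$ being the definition of matching. Restrict to the slice containing $Y_z$, and decompose $f$ as in (13).

The match constructed in §5.2 is $\varphi_1=\omega_n\varphi_p+\varphi_2$, where $\varphi_2$ vanishes on $Z$. By (14), (15) and the induction hypothesis,
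$$\Omega_n(z,\varphi_1)=c_n(z)\,\widetilde\Omega_n(z,f_q)=c_n(z)\,\widetilde\Omega_n(z,f).$$
Apply Lemma 6.1.1 to $\varphi-\varphi_1$. ∎

Finally, let $n=n_1+\dots+n_k$ and $x=\mathrm{diag}(z_1w_0,\dots,z_kw_0)$, with blocks of sizes $n_i$. Iterating the partial integrals of §1.4 gives functions on $\prod S_{n_i}$ and on $\prod\widetilde G_{n_i}$. Define $I(x,\varphi)$ and $J(x,f)$ by applying $\Omega_{n_i}(z_i,\cdot)$, respectively $\widetilde\Omega_{n_i}(z_i,\cdot)$, in the $i$-th variable.

**Corollary 6.2.2.** *If $\varphi$ and $f$ match, then*
$$I(x,\varphi)=\prod_{i=1}^k c_{n_i}(z_i)\,\rho(z_iw_0)^{n_{i+1}+\dots+n_k}\cdot J(x,f).$$

*Proof.* Multiply both functions by the same smooth function of $\Delta_{n_1},\Delta_{n_1+n_2},\dots$, compactly supported in $(F^\times)^k$ and equal to $1$ at $x$. The partial integrals are then Schwartz functions. As in Lemma 1.4.2, they match up to the factor $\prod_i\rho(x_i)^{n_{i+1}+\dots+n_k}$. Apply Theorem 6.2.1 in each variable in turn. ∎
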